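\documentclass[12pt]{scrartcl}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\CLH}{\mathrm{CLH}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\QMA}{\mathsf{QMA}}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{construction}[definition]{Construction}
\newtheorem{remark}[definition]{Remark}
\newtheorem{example}[definition]{Example}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\roman*)}

\begin{document}

\title{Commuting Hamiltonians on the square lattice are in NP}
\author{Claude}
\date{Autonomous unpublished manuscript}
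\maketitle

\begin{abstract}
The commuting local Hamiltonian problem asks whether a family of commuting local projections has a non-zero product. On the square lattice it was known to be in $\NP$ for qubits and qutrits, and for special types of projections. We prove that it is in $\NP$ for every local dimension and every interaction range, with no further condition on the terms. This answers the question of Bravyi and Vyalyi for two-dimensional lattices. The proof expands the ground space dimension as a state sum over a skeleton of nested intervals on each lattice line. The value of the sum does not depend on the skeleton, and an averaging argument finds a skeleton for which one non-zero summand is described by tree tensor networks of polynomial size.
\end{abstract}

\tableofcontents

\section{Introduction and summary}

A commuting Hamiltonian on the square lattice is, in its standard form, the following datum. Each site $(c,k)\in\{1,\dots,n\}^2$ carries a copy of $\C^d$. Each plaquette $\{c,c+1\}\times\{k,k+1\}$ carries an orthogonal projection $Q_{c,k}$ acting on its four sites, and these projections commute with one another. The problem $\CLH(d)$ is to decide whether
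\begin{equation}\label{eq:P}
P:=\prod_{c,k=1}^{n-1}Q_{c,k}
\end{equation}
is non-zero, that is, whether $\sum_{c,k}(1-Q_{c,k})$ has a state of zero energy.

Without commutativity, estimating ground state energies on the square lattice is $\QMA$-complete \cite{OT}. For diagonal terms one has a classical constraint satisfaction problem. Bravyi and Vyalyi \cite{BV} raised the question of where commuting Hamiltonians lie between these extremes, and proved that two-body commuting Hamiltonians are in $\NP$. Their certificate describes a ground state with only short-range entanglement. For plaquette terms such a state need not exist, since the class contains the toric code and the Levin--Wen models.

Later work has dealt with small local dimensions or special terms. Aharonov and Eldar \cite{AE} treated three-body terms on qubits, and on qutrits under a geometric assumption. Schuch \cite{Sch} proved $\CLH(2)\in\NP$, and Aharonov, Kenneth and Vigdorovich \cite{AKV} gave a constructive treatment of qubits on more general two-dimensional complexes. Irani and Jiang \cite{IJ} proved $\CLH(3)\in\NP$, and also covered terms that are tensor products of one-site operators. Bostanci and Hwang \cite{BH} covered Hamiltonians whose terms have rank one, for all~$d$.

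The approach closest to ours is that of Hastings \cite{Ha}. He groups each column into one large site, applies the method of \cite{BV}, and studies the resulting central elements as matrix product operators. This gives further special cases and part of a proof in general. To our knowledge the unrestricted problem has remained open for every $d\geqslant4$.

\medskip

Our main result, Theorem~\ref{thm:main}, is that
\begin{equation}
\CLH(d)\in\NP\qquad\text{for every } d .
\end{equation}
The ground state energy problem for commuting Hamiltonians of any fixed range on a rectangle, cylinder or torus is then in $\NP$ as well (Theorem~\ref{thm:range}). So it is not $\QMA$-hard unless $\QMA=\NP$. We assume neither translation invariance nor any form of topological order.

The argument has a parallel in the work of Carqueville, Mulevi\v{c}ius, Runkel, Schaumann and Scherl on generalised orbifolds \cite{CMRSS}. They carry out a state sum inside a given field theory and show that it can be evaluated on any admissible skeleton, so that the skeleton may be chosen to suit the computation. We have a similar freedom for the number $\tr P$. As there is no field theory at hand, both the skeleta and their labels have to be defined afresh, and no theorem of \cite{CMRSS} is used. The proof has three parts.

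\subsubsection*{Admissible skeleta}

We work on one line $\{c\}\times\{1,\dots,n\}$ at a time. A skeleton is obtained by partitioning the line into intervals, removing the end sites of each interval, partitioning what remains, and so on. Admissible skeleta meet two competing needs. Their break points can be moved over ranges comparable to the lengths of the intervals, which allows averaging (Lemma~\ref{lem:Whitney}). They are also all compatible with one fixed binary tree, that of the dyadic intervals (Theorem~\ref{thm:few}). Hence different lines may use different skeleta.

\subsubsection*{Decorations with small multiplicities}

The lines to the left of a given line are summarised by an operator $b$ on it. Let $N(J)$ be the algebra of operators on an interval $J$ that commute with $b$, and let $J^\circ$ be $J$ without its end sites. We label $J$ by a simple $N(J)$-module and a simple $N(J^\circ)$-module. The cost of the label is the multiplicity of the second in the first.

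Nets of algebras of this kind are studied as boundary algebras of topologically ordered models \cite{JNPW,HJJY}. In \cite{HJJY} a finite index condition is imposed as a hypothesis, and no such condition is available here. However, the logarithm of the multiplicity is at most a difference of logarithmic dimensions, and such differences telescope as the ends of $J$ move. A suitable skeleton therefore has small multiplicities (Proposition~\ref{prop:light}).

\subsubsection*{Certificates}

A decorated skeleton singles out an eigenvector $\xi$ of $b$. Projecting the line onto $\xi$ gives the operator $b^+$ for the next line. Small multiplicities imply that $b^+$ has polynomial rank across every dyadic interval, and the bound does not depend on the rank of $b$. So ranks do not accumulate from line to line. The vector $\xi$ may have no short description, but it can be replaced by a small tree network with the same effect (Proposition~\ref{prop:step}). These networks and the operators $b$ form the certificate.

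\medskip

Section~\ref{sec:skeleta} introduces skeleta, with one counting argument postponed to Appendix~\ref{app:few}. Section~\ref{sec:decorated} treats decorations and proves the rank bound. The verifier is constructed in Section~\ref{sec:certificates}. Appendix~\ref{app:range} deals with general finite-range terms and records what the method gives in higher dimensions.

\section{Combinatorial preliminaries}\label{sec:skeleta}

This section involves no operators. In Section~\ref{sec:Whitney} we partition a single interval, and in Section~\ref{sec:skel} we iterate. Throughout, $d\geqslant2$, logarithms are to base $2$ unless indicated otherwise, and $n\geqslant4$ is a power of~$2$. The last condition can be arranged by adding sites and identity terms.

\subsection{Whitney partitions}\label{sec:Whitney}

A line has \textsl{sites} $1,\dots,n$ and \textsl{cuts} $0,\dots,n$. An \textsl{interval} is a set of sites $(x,y]=\{x+1,\dots,y\}$, which is empty if $y\leqslant x$. The \textsl{interior} of $J=(x,y]$ is
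\begin{equation}
J^\circ=(x+1,y-1] ,
\end{equation}
and the elements of $J\setminus J^\circ$ are its \textsl{end sites}. A cut $u$ is \textsl{inside} $(x,y]$ if $x<u<y$.

The following is a flexible version of the Whitney decomposition of an interval.

\begin{definition}
Let $K=(a,a']$ have $t\geqslant1$ sites. We divide the cuts $a,\dots,a'$ into consecutive runs $X_0<X_1<\dots<X_r$, called \textsl{windows}. If $t<4$, all windows are singletons. Otherwise let $g\geqslant0$ be given by $4\cdot2^g\leqslant t<8\cdot2^g$. The windows are
\begin{itemize}
\item $\{a\}$, and $\{x : 2^k\leqslant x-a<2^{k+1}\}$ for $0\leqslant k<g$,
\item the central window $\{x : a+2^g\leqslant x\leqslant a'-2^g\}$,
\item the images of the windows in the first item under $x\mapsto a+a'-x$.
\end{itemize}
A \textsl{Whitney partition} of $K$ consists of the \textsl{pieces} $(x_{i-1},x_i]$, $1\leqslant i\leqslant r$, for some choice of cuts $x_i\in X_i$.
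\end{definition}

The central window has between $2\cdot2^g$ and $6\cdot2^g$ elements. Hence the sizes of adjacent windows differ by a factor of at most $12$.

\begin{lemma}\label{lem:Whitney}
Let $K=(a,a']$ be non-empty.
\begin{enumerate}
\item A Whitney partition of $K$ has at most $2\log n$ pieces. Each piece $J=(x,y]$ satisfies
\begin{equation}\label{eq:size}
|J|\leqslant16(x-a+1),\qquad |J|\leqslant16(a'-y+1).
\end{equation}
\item Let $D$ be a real function on intervals with $0\leqslant D(J)\leqslant|J|$. Then $K$ has a Whitney partition whose pieces satisfy
\begin{equation}
\sum_J\big(D(J)-D(J^\circ)\big)\leqslant30\log n .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The case $t<4$ is clear. Otherwise $r=2g+2\leqslant2\log n$. By symmetry it suffices to prove the first inequality in \eqref{eq:size}. If $2(x-a+1)\geqslant2^g$, it follows from $|J|\leqslant t<8\cdot2^g$. If not, then $g\geqslant2$. In that case either $x=a$ and $y=a+1$, or $2^k\leqslant x-a<2^{k+1}$ for some $k\leqslant g-2$, and then $y-a<2^{k+2}\leqslant4(x-a)$.

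(ii) Choose the cuts $x_i\in X_i$ independently and uniformly. Consider a piece $J=(x,y]$ with $x\in X$ and $y\in Y$ for adjacent windows $X<Y$, and put $\ell=|X|+|Y|$. Writing $D(x,y)$ for $D((x,y])$, we have
\[
D(J)-D(J^\circ)=\big[D(x,y)-D(x,y-1)\big]+\big[D(x,y-1)-D(x+1,y-1)\big].
\]
All values of $D$ here lie in $[0,\ell]$. For fixed $x$, the sum of the first bracket over $y\in Y$ telescopes, so it is at most $\ell$. For fixed $y$, the same holds for the sum of the second bracket over $x\in X$. The expectation of $D(J)-D(J^\circ)$ is thus at most
\[
\frac{\ell}{|Y|}+\frac{\ell}{|X|}\leqslant2+12+\frac1{12}<15 .
\]
Now sum over the pieces and take a partition for which the sum does not exceed its expectation.
\end{proof}

\subsection{Skeleta}\label{sec:skel}

The \textsl{dyadic intervals} are the intervals $(j2^l,(j+1)2^l]\subset(0,n]$ with integers $j,l\geqslant0$. They form a binary tree, and we write $\sigma',\sigma''$ for the two halves of a dyadic interval $\sigma$ with $|\sigma|>1$.

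The \textsl{height} of a cut $0<u<n$ is the largest $l$ such that $2^l$ divides $u$. Between two cuts of equal height lies a higher one. So an interval with at least two sites has a unique highest cut inside it, which we call its \textsl{pivot}.

\begin{definition}
Let $K$ be a non-empty interval. If $|K|\geqslant2$, an \textsl{admissible partition} of $K$ is obtained by splitting $K$ at its pivot and taking a Whitney partition of each part. If $|K|=1$, the only admissible partition is $\{K\}$.
\end{definition}

By Lemma~\ref{lem:Whitney}, an admissible partition has at most $4\log n$ pieces. For every $D$ as in that lemma, there is an admissible partition with
\begin{equation}\label{eq:average}
\sum_J\big(D(J)-D(J^\circ)\big)\leqslant60\log n .
\end{equation}

\begin{definition}
A \textsl{skeleton} of a non-empty interval $K$ is, recursively, a partition of $K$ into non-empty intervals together with a skeleton of $J^\circ$ for each piece $J$ with $J^\circ\neq\varnothing$. The partitions that occur are its \textsl{families}, and their pieces are its \textsl{cells}. The pieces of the partition of $K$ are the \textsl{top cells}, and those of the partition of $J^\circ$ are the \textsl{children} of $J$. A skeleton is \textsl{admissible} if all its families are admissible.
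\end{definition}

Two distinct cells are either disjoint, or one lies in the interior of the other. Every site of $K$ is an end site of exactly one cell, namely the smallest cell containing it.

Given a skeleton of $(0,n]$ and a dyadic interval $\sigma$, let $\mathcal M_\sigma$ be the set of cells which are maximal among those contained in $\sigma$. These cells are pairwise disjoint.

\begin{theorem}\label{thm:few}
For every admissible skeleton of $(0,n]$ and every dyadic interval $\sigma$, the cells in $\mathcal M_\sigma$ belong to at most $35$ families, and they cover all but at most $68$ sites of $\sigma$.
\end{theorem}

The reason is that splitting at pivots prevents many cells from overlapping $\sigma$ only partially. The count is carried out in Appendix~\ref{app:few}.

\section{Decorated skeleta}\label{sec:decorated}

We now attach algebraic data to skeleta. Let $H=H_1\otimes\dots\otimes H_n$ with $H_k=\C^d$. For a set of sites $E$ we write $H_E=\bigotimes_{k\in E}H_k$, and we regard $\End(H_E)$ as a subalgebra of $\End(H)$. A self-adjoint operator $b\in\End(H)$ is fixed throughout the section.

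\subsection{The net of commutants}

For an interval $J$ put
\begin{equation}
N(J)=\{x\in\End(H_J) : xb=bx\},\qquad N(\varnothing)=\C1 .
\end{equation}
These are unital $*$-algebras. They increase with $J$, and the algebras of disjoint intervals commute. If $z$ is a minimal central projection of $N(J)$, then $zN(J)$ is a full matrix algebra. We write $\Delta(z)$ for the dimension of its simple module, so that $1\leqslant\Delta(z)\leqslant d^{|J|}$.

\begin{definition}
A \textsl{label} of a non-empty interval $J$ is a pair $(z,z^\circ)$ of minimal central projections of $N(J)$ and $N(J^\circ)$ with $zz^\circ\neq0$. Its \textsl{multiplicity} $m(z,z^\circ)\geqslant1$ is the number of times the simple $z^\circ N(J^\circ)$-module occurs in the restriction of the simple $zN(J)$-module to $N(J^\circ)$.
\end{definition}

We use three elementary facts. First, comparing dimensions gives
\begin{equation}\label{eq:mult}
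m(z,z^\circ)\leqslant\Delta(z)/\Delta(z^\circ).
\end{equation}
Second, the products $zz^\circ$ are mutually orthogonal projections with
\begin{equation}\label{eq:bubble}
\sum_{(z,z^\circ)}zz^\circ=1 .
\end{equation}
Third, a minimal projection $e\leqslant z^\circ$ of $N(J^\circ)$ has rank $m(z,z^\circ)$ on the simple $zN(J)$-module. Hence the projection $p=ez$ satisfies
\begin{equation}\label{eq:corner}
\dim pN(J)p=m(z,z^\circ)^2 .
\end{equation}

\begin{example}
Let $|J|\geqslant3$. If $b=1$, then $J$ has a single label, of multiplicity $d^2$. If $d=2$ and $b$ is the product of the Pauli matrices $Z$ on all sites, like a string operator of the toric code, then $N(J)$ consists of the even operators on $J$. There are four labels, each of multiplicity $2$.

In general $N(J)$ has no special structure. Any unital $*$-subalgebra of $\End(H_J)$ is the commutant of two self-adjoint operators $a_1,a_2$. It equals $N(J)$ for $b=a_1\otimes c_1+a_2\otimes c_2$, where $c_1,c_2$ are linearly independent self-adjoint operators on a site outside $J$. This is why the intervals will be chosen depending on $b$.
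\end{example}

\subsection{Light decorations}

\begin{definition}
A \textsl{decoration} of a skeleton assigns to each cell $J$ a label $(z_J,z_J^\circ)$ and a minimal projection $e_J\leqslant z_J^\circ$ of $N(J^\circ)$. We write
\begin{equation}
p_J=e_Jz_J\in N(J),\qquad m_J=m(z_J,z_J^\circ),
\end{equation}
and we require $e_J\leqslant p_{J'}$ for every child $J'$ of $J$. A decoration is \textsl{light} if every family $\mathcal F$ satisfies
\begin{equation}
\prod_{J\in\mathcal F}m_J\leqslant d^{120\log n}.
\end{equation}
\end{definition}

It follows that $p_J\leqslant p_{J'}$ for all cells $J'\subset J$.

\begin{remark}
Let $\rho$ be a positive functional on $\End(H)$ and fix a skeleton. Insert \eqref{eq:bubble} for every cell, and resolve into minimal projections from the smallest cells upwards. This writes $\rho(1)$ as a sum of non-negative weights over decorations, with a total that is independent of the skeleton. It is our counterpart of the internal state sum of \cite{CMRSS}, with \eqref{eq:bubble} in the role of the bubble move. We need only one summand, and we may choose each family after the labels of the larger cells have been fixed.
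\end{remark}

Put
\begin{equation}
\gamma=\frac1{2d^{2n}} .
\end{equation}

\begin{proposition}\label{prop:light}
Let $K$ be a non-empty interval and let $\rho$ be a non-zero positive functional on $\End(H)$. Then there are an admissible skeleton of $K$ with a light decoration, and a minimal projection $e$ of $N(K)$, such that $e\leqslant p_J$ for all cells $J$ and
\begin{equation}
\rho(e)\geqslant\gamma^{|K|}\rho(1).
\end{equation}
\end{proposition}

\begin{proof}
We use induction on $|K|$, and normalise $\rho(1)=1$.

\textsl{The top cells.} For an interval $J$ put
\[
D(J)=\sum_z\rho(z)\log_d\Delta(z),
\]
where $z$ runs over the minimal central projections of $N(J)$. Then $0\leqslant D(J)\leqslant|J|$. Choose an admissible partition $J_1,\dots,J_r$ of $K$ satisfying \eqref{eq:average}.

\textsl{Their labels.} For a tuple $\lambda=((z_i,z_i^\circ))_{i=1}^r$ of labels of $J_1,\dots,J_r$, let $q^\lambda=\prod_iz_iz_i^\circ$. These are non-zero, mutually orthogonal projections with sum $1$. So there are at most $d^n$ tuples, and $\lambda\mapsto\rho(q^\lambda)$ is a probability distribution. Its marginals for $z_i$ and for $z_i^\circ$ are $\rho(z_i)$ and $\rho(z_i^\circ)$.

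By \eqref{eq:mult}, the non-negative random variable $\sum_i\log_d m(z_i,z_i^\circ)$ has expectation at most
\[
\sum_i\big(D(J_i)-D(J_i^\circ)\big)\leqslant60\log n .
\]
By Markov's inequality it is at most $120\log n$ with probability at least $1/2$. Hence we can fix $\lambda$ such that
\begin{equation}\label{eq:toplabels}
\prod_im(z_i,z_i^\circ)\leqslant d^{120\log n},\qquad\rho(q^\lambda)\geqslant\frac1{2d^n}.
\end{equation}

\textsl{Their interiors.} Put $q_0=q^\lambda$. For $i=1,\dots,r$ in turn, we choose a minimal projection $e_i$ of $N(J_i^\circ)$ and put $q_i=q_{i-1}e_i$. Every element of $N(J_i^\circ)$ commutes with $z_i$, with $z_i^\circ$, and with all operators on the other pieces. So $e_i$ commutes with $q_{i-1}$, and $q_i$ is a projection.

If $J_i^\circ$ is empty, take $e_i=1$. Otherwise apply the induction hypothesis to $J_i^\circ$ and the functional $x\mapsto\rho(q_{i-1}xq_{i-1})$. This gives $e_i$, together with a lightly decorated admissible skeleton of $J_i^\circ$. In both cases
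\[
\rho(q_i)\geqslant\gamma^{|J_i^\circ|}\rho(q_{i-1})>0 .
\]
In particular $e_iz_i^\circ\neq0$, so $e_i\leqslant z_i^\circ$ by minimality. We decorate $J_i$ by $(z_i,z_i^\circ)$ and $e_i$. By \eqref{eq:toplabels} the resulting decoration is light.

\textsl{The projection $e$.} The projection $q_r=\prod_ip_{J_i}$ lies in $N(K)$, where it is a sum of at most $d^n$ minimal projections. Let $e$ be one of these with $\rho(e)$ maximal. Then $e\leqslant p_J$ for all cells $J$. Since $\sum_i|J_i^\circ|\leqslant|K|-1$, we obtain
\[
\rho(e)\geqslant\frac1{d^n}\cdot\gamma^{|K|-1}\cdot\frac1{2d^n}=\gamma^{|K|}. \qedhere
\]
\end{proof}

\subsection{Compressing a strip of plaquettes}\label{sec:compress}

Fix an admissible skeleton of $(0,n]$ with a light decoration. For each dyadic interval $\sigma$ define the projection
\begin{equation}
\pi_\sigma=\prod_{M\in\mathcal M_\sigma}p_M\in N(\sigma).
\end{equation}
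Every cell in $\mathcal M_{\sigma'}$ or $\mathcal M_{\sigma''}$ is contained in a cell of $\mathcal M_\sigma$. Therefore
\begin{equation}\label{eq:nested}
\pi_\sigma\leqslant\pi_{\sigma'}\pi_{\sigma''}.
\end{equation}

Let $G=G_1\otimes\dots\otimes G_n$ with $G_k=\C^d$ be a second line. A \textsl{strip compatible with $b$} is a list of projections $Q_1,\dots,Q_{n-1}$ on $H\otimes G$ which commute with each other and with $b\otimes1$, and such that $Q_k$ acts only on $H_k,H_{k+1},G_k,G_{k+1}$. We put $Q=Q_1\cdots Q_{n-1}$ and
\begin{equation}
R=d^{10^4\log n}=n^{10^4\log d}.
\end{equation}

\begin{proposition}\label{prop:rank}
For every strip compatible with $b$ and every dyadic interval $\sigma$, there is an expansion
\begin{equation}\label{eq:expansion}
(\pi_\sigma\otimes1)\,Q\,(\pi_\sigma\otimes1)=\sum_{l=1}^Ru_l\otimes v_l\otimes w_l
\end{equation}
with $u_l\in\End(H_\sigma)$, $v_l\in\End(G_\sigma)$ and $w_l\in\End(H_{\sigma^c}\otimes G_{\sigma^c})$.
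\end{proposition}

\begin{proof}
Expand $Q_k$ in a basis of $\End(G_k\otimes G_{k+1})$. Each coefficient commutes with $b$, so
\[
Q_k\in N(\{k,k+1\})\otimes\End(G_k\otimes G_{k+1}).
\]
For $M\in\mathcal M_\sigma$, let $Q_M\in N(M)\otimes\End(G_M)$ be the product of those $Q_k$ with $\{k,k+1\}\subset M$. Let $Q''=\prod_MQ_M$, and let $Q'$ be the product of all remaining $Q_k$. As the $Q_k$ commute, $Q=Q'Q''$.

Put $e=\prod_Me_M$ and $z=\prod_Mz_M$, so that $\pi:=\pi_\sigma=ez=ze$. No factor of $Q'$ acts at a site of any $M^\circ$, so $Q'$ commutes with $e$. Each $z_M$ is central in $N(M)$, so $Q''$ commutes with $z$. Omitting the factors $\otimes\,1$, we find
\begin{equation}\label{eq:factor}
\pi Q\pi=z\,(eQ'e)\,(zQ''z)\,e=(\pi Q'\pi)(\pi Q''\pi)=(\pi Q'\pi)\prod_{M\in\mathcal M_\sigma}p_MQ_Mp_M .
\end{equation}

By \eqref{eq:corner}, $p_MQ_Mp_M$ is a sum of $m_M^2$ elementary tensors in $\End(H_M)\otimes\End(G_M)$. Within $\sigma$, the operator $Q'$ acts only at the sites of $E=\sigma\setminus\bigcup_MM^\circ$. Expanding $Q'$ in the matrix units of $H_E$ and $G_E$ therefore writes $\pi Q'\pi$ as a sum of $d^{4|E|}$ terms $u\otimes v\otimes w$ as in \eqref{eq:expansion}. Thus \eqref{eq:factor} is a sum of $d^{4|E|}\prod_Mm_M^2$ such terms.

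By Theorem~\ref{thm:few} and lightness,
\[
|E|\leqslant68+2\cdot35\cdot4\log n\leqslant314\log n,\qquad\prod_Mm_M\leqslant d^{35\cdot120\log n}.
\]
The number of terms is therefore at most $d^{(1256+8400)\log n}\leqslant R$.
\end{proof}

\section{Certificates}\label{sec:certificates}

After recalling tree networks in Section~\ref{sec:networks}, we show in Section~\ref{sec:step} that they describe the passage from one line to the next. Section~\ref{sec:verifier} assembles these steps into a verifier. We write $\|\cdot\|$, $\|\cdot\|_1$ and $\|\cdot\|_2$ for the operator, trace and Hilbert--Schmidt norms.

\subsection{Review of tree networks}\label{sec:networks}

The material here is standard, see \cite{SDV,HK}. We include proofs because we need bounds on the entries.

\begin{definition}
A \textsl{network} of width at most $w$ consists of
\begin{itemize}
\item an integer $1\leqslant r_\sigma\leqslant w$ for each dyadic interval $\sigma$, with $r_{(0,n]}=1$,
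\item matrices $t_{\sigma,l}\in\End(\C^d)$, $1\leqslant l\leqslant r_\sigma$, for $|\sigma|=1$,
\item complex numbers $c_\sigma(l,l',l'')$, with $l\leqslant r_\sigma$, $l'\leqslant r_{\sigma'}$, $l''\leqslant r_{\sigma''}$, for $|\sigma|>1$.
\end{itemize}
The matrix entries and the numbers $c_\sigma(l,l',l'')$ are its \textsl{entries}. For $|\sigma|>1$ define recursively
\begin{equation}\label{eq:network}
t_{\sigma,l}=\sum_{l',l''}c_\sigma(l,l',l'')\;t_{\sigma',l'}\otimes t_{\sigma'',l''}\in\End(H_\sigma).
\end{equation}
The network \textsl{represents} the operator $t_{(0,n],1}$.
\end{definition}

The \textsl{dyadic rank} of $x\in\End(H)$ is the maximum, over dyadic intervals $\sigma$, of the rank of $x$ as a tensor in $\End(H_\sigma)\otimes\End(H_{\sigma^c})$.

\begin{lemma}\label{lem:networks}
\begin{enumerate}
\item A non-zero operator $x$ with $\|x\|\leqslant1$ and dyadic rank at most $R$ is represented by a network of width at most $R$ with entries of modulus at most $d^n$.
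\item Let networks of width at most $w$ be given for $W,b\in\End(H)$ and $b'\in\End(G)$. Let $Q_k$, $1\leqslant k<n$, be arbitrary operators on $H_k,H_{k+1},G_k,G_{k+1}$. Suppose that all entries lie in $2^{-s}\Z[i]$. Then $\tr b'$ and
\[
\big\|\tr_H\big((Wb\otimes1)Q_1\cdots Q_{n-1}\big)-b'\big\|_2^2
\]
can be computed exactly, in time polynomial in $n$, $d$, $w$, $s$ and the bit length of the entries.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $U_\sigma\subset\End(H_\sigma)$ be the smallest subspace with $x\in U_\sigma\otimes\End(H_{\sigma^c})$. Then $\dim U_\sigma\leqslant R$ and $U_\sigma\subset U_{\sigma'}\otimes U_{\sigma''}$. Take $t_{(0,n],1}=x$, and for all other $\sigma$ take an orthonormal basis $(t_{\sigma,l})_l$ of $U_\sigma$. The entries are then bounded by $\max(1,\|x\|_2)\leqslant d^n$.

(ii) Write $Q_k=\sum_j\alpha_j\otimes\beta_{k,j}$, where $\alpha_j$ runs over the $d^4$ matrix units of $H_k\otimes G_k$. Then
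\[
Q_1\cdots Q_{n-1}=\sum_{j_1,\dots,j_{n-1}}\ \bigotimes_{k=1}^n\beta_{k-1,j_{k-1}}\alpha_{j_k},
\]
where the undefined factors for $k=1,n$ are omitted.

This yields a network of width at most $w^2d^8$ for the partial trace. Its index at $\sigma=(x,y]$ consists of the indices of $W$ and $b$ at $\sigma$, together with $j_x$ and $j_y$. Its leaves are partial traces over single sites. Its coefficients are the products of those of $W$ and $b$ with Kronecker symbols that match the indices $j$.

The inner product of two represented operators is found by computing the inner products of all their $t_{\sigma,l}$, from the leaves upwards, using \eqref{eq:network}. This gives both quantities, since the identity has a network of width $1$. Every number that occurs is a sum of at most $(wd)^{O(n)}$ products of $O(n)$ entries or their conjugates, so it has polynomial bit length.
\end{proof}

\subsection{From one line to the next}\label{sec:step}

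\begin{proposition}\label{prop:step}
Let $0\leqslant b\leqslant1$ be an operator on $H$ of dyadic rank at most $R$. Let $Q$ be the product of a strip compatible with $b$, and let $\rho$ be a non-zero positive functional on $\End(H)$. Then there is a unit vector $\xi\in H$ such that, with
\begin{equation}
b^+=\tr_H\big((|\xi\rangle\langle\xi|\,b\otimes1)Q\big)\in\End(G),
\end{equation}
the following hold.
\begin{enumerate}
\item $\rho(|\xi\rangle\langle\xi|)\geqslant\gamma^n\rho(1)$.
\item $0\leqslant b^+\leqslant1$, and $b^+$ has dyadic rank at most $R$.
\item If $b^+\neq0$, then $b^+=\tr_H((Wb\otimes1)Q)$ for an operator $W$ that is represented by a network of width at most $R^2$ with entries of modulus at most $d^n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Proposition~\ref{prop:light} to $K=(0,n]$. The algebra $N(K)$ is the full commutant of $b$, so its minimal projection $e$ equals $|\xi\rangle\langle\xi|$ for an eigenvector $\xi$ of $b$, say with eigenvalue $\mu$. This proves (i). Moreover $\pi_\sigma\xi=\xi$ for all dyadic $\sigma$.

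(ii) Put $T=(b\otimes1)Q$. Its two factors commute, so $0\leqslant T\leqslant1$ and hence $0\leqslant b^+\leqslant1$. For each dyadic $\sigma$, Proposition~\ref{prop:rank} gives
\[
b^+=\mu\,\langle\xi|\pi_\sigma Q\pi_\sigma|\xi\rangle=\mu\sum_{l=1}^Rv_l\otimes\langle\xi|u_l\otimes w_l|\xi\rangle .
\]
The last factor is an operator on $G_{\sigma^c}$, so the rank across $\sigma$ is at most $R$.

(iii) For $X\in\End(H_\sigma)$ put
\[
\Theta_\sigma(X)=\tr_{H_\sigma}\big((X\otimes1)T\big)\in\End(H_{\sigma^c}\otimes G).
\]
Partial traces can be taken one after the other, in either order. Hence
\begin{equation}\label{eq:replace}
\Theta_\sigma(X'\otimes X'')\ \text{ depends only on }\ \Theta_{\sigma'}(X')\ \text{ and }\ \Theta_{\sigma''}(X'').
\end{equation}

Let $\mathcal B_\sigma$ be the set of matrix units for an orthonormal basis of $\pi_\sigma H_\sigma$. For $X\in\mathcal B_\sigma$ we may replace $T$ in $\Theta_\sigma(X)$ by
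\[
\pi_\sigma T\pi_\sigma=(b\otimes1)\,\pi_\sigma Q\pi_\sigma .
\]
Both factors on the right have rank at most $R$ as tensors in $\End(H_\sigma)\otimes\End(H_{\sigma^c}\otimes G)$. So the span $V_\sigma$ of $\Theta_\sigma(\mathcal B_\sigma)$ has dimension at most $R^2$. It is non-zero, because $b^+\neq0$ implies $\pi_\sigma T\pi_\sigma\neq0$.

For $\sigma\neq(0,n]$, choose elements $X_{\sigma,l}\in\mathcal B_\sigma$ whose images form a basis of $V_\sigma$ with determinant of maximal modulus, as in the proof of Auerbach's lemma. By Cramer's rule, every element of $\Theta_\sigma(\mathcal B_\sigma)$ has coordinates of modulus at most $1$ in this basis. At the root put $X_{(0,n],1}=|\xi\rangle\langle\xi|$.

Let $|\sigma|>1$. By \eqref{eq:nested}, $X_{\sigma,l}$ is a linear combination of the operators $X'\otimes X''$ with $X'\in\mathcal B_{\sigma'}$ and $X''\in\mathcal B_{\sigma''}$. These are orthonormal, there are at most $d^{2n}$ of them, and $\|X_{\sigma,l}\|_2=1$. So the moduli of the coefficients sum to at most $d^n$. Using \eqref{eq:replace} and the chosen bases, we obtain
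\[
\Theta_\sigma(X_{\sigma,l})=\sum_{l',l''}c_\sigma(l,l',l'')\,\Theta_\sigma(X_{\sigma',l'}\otimes X_{\sigma'',l''}),\qquad|c_\sigma(l,l',l'')|\leqslant d^n .
\]

Take the network with these coefficients, and with $t_{\sigma,l}=X_{\sigma,l}$ at the leaves. Induction on $|\sigma|$ and \eqref{eq:replace} give $\Theta_\sigma(t_{\sigma,l})=\Theta_\sigma(X_{\sigma,l})$ for all $\sigma$ and $l$. At the root this is the claim.
\end{proof}

\subsection{Definition of the verifier}\label{sec:verifier}

About the encoding of an instance we assume only that the entries of the $Q_{c,k}$ can be approximated to $s$ bits in time polynomial in $s$ and the input length. This holds, for example, if they are Gaussian rationals.

Add a line $c=n+1$ and put $Q_{n,k}=1$. For $1\leqslant c\leqslant n$ let $Q^{(c)}=Q_{c,1}\cdots Q_{c,n-1}$, so that $Q^{(1)}\cdots Q^{(n)}=P\otimes1$. For operators $W,b$ on line $c$, define an operator on line $c+1$ by
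\begin{equation}
\Phi_c(W,b)=\tr_{\text{line }c}\big((Wb\otimes1)Q^{(c)}\big).
\end{equation}
Since $\|\Phi_c(W,b)\|\leqslant\|Wb\|_1\|Q^{(c)}\|$, we have
\begin{equation}\label{eq:Phi}
\|\Phi_c(W,b)\|_2\leqslant d^n\,\|W\|_2\,\|b\|_2\,\|Q^{(c)}\| ,
\end{equation}
and the same bound holds with any operator in place of $Q^{(c)}$.

Put
\begin{equation}
B=(2d^{n+1}R^4)^{2n},\qquad\Gamma=d^nB,\qquad\delta=\gamma^{n^2},\qquad\varepsilon=\frac{\delta}{8nd^n\Gamma^n},
\end{equation}
and let $s$ be the least integer with $2^s\geqslant16n2^n\Gamma^2/\varepsilon$. Then $s=O(n^3\log d)$.

Call a network \textsl{bounded} if it has width at most $R^2$ and entries of modulus at most $2d^n$. The operator represented by a network is multilinear in the data at the $2n-1$ dyadic intervals. So \eqref{eq:network} shows that a bounded network represents an operator with $\|\cdot\|_2\leqslant B$. It also shows that, if the entries of two bounded networks of the same shape differ by at most $2^{-s}$, then their operators differ by at most $2nB2^{-s}$ in this norm.

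\begin{construction}\label{con:verifier}
A \textsl{certificate} consists of bounded networks with entries in $2^{-s}\Z[i]$, representing operators $W_1,\dots,W_n$ and $b_2,\dots,b_{n+1}$ on the lines indicated by their indices. The \textsl{verifier} checks this format, sets $b_1=1$, and proceeds as follows.
\begin{enumerate}
\item It computes matrices $\widetilde Q_{c,k}$ with entries in $\Z[\frac12,i]$ and $\|\widetilde Q_{c,k}-Q_{c,k}\|\leqslant2^{-s}$. Let $\widetilde\Phi_c$ be defined like $\Phi_c$, using these matrices.
\item It tests whether $\|\widetilde\Phi_c(W_c,b_c)-b_{c+1}\|_2\leqslant\varepsilon$ for $c=1,\dots,n$.
\item It tests whether $|\tr b_{n+1}|\geqslant\delta/2$.
\end{enumerate}
It accepts if all tests succeed.
\end{construction}

The ordered product of the $\widetilde Q_{c,k}$ differs from $Q^{(c)}$ by at most $2^{n-s}$ in operator norm. By \eqref{eq:Phi}, every certificate therefore satisfies
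\begin{equation}\label{eq:approx}
\|\widetilde\Phi_c(W_c,b_c)-\Phi_c(W_c,b_c)\|_2\leqslant\Gamma^22^{n-s}\leqslant\varepsilon/2 .
\end{equation}

\begin{lemma}\label{lem:sound}
If the verifier accepts some certificate, then $P\neq0$.
\end{lemma}

\begin{proof}
Define $\hat b_1=1$ and $\hat b_{c+1}=\Phi_c(W_c,\hat b_c)$. Then
\begin{equation}\label{eq:total}
\tr\hat b_{n+1}=\tr\big((W_1\otimes\dots\otimes W_n\otimes1)(P\otimes1)\big).
\end{equation}
Test (ii), together with \eqref{eq:Phi} and \eqref{eq:approx}, gives
\[
\|\hat b_{c+1}-b_{c+1}\|_2\leqslant\Gamma\,\|\hat b_c-b_c\|_2+2\varepsilon .
\]
Hence $\|\hat b_{n+1}-b_{n+1}\|_2\leqslant2n\Gamma^n\varepsilon$, and the two traces differ by at most $2nd^n\Gamma^n\varepsilon=\delta/4$. By test (iii), the number \eqref{eq:total} is non-zero.
\end{proof}

\begin{lemma}\label{lem:complete}
If $P\neq0$, then the verifier accepts some certificate.
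\end{lemma}

\begin{proof}
We first construct exact operators $b_c$ on line $c$, for $c=1,\dots,n+1$, such that
\begin{enumerate}[label=(\alph*)]
\item $0\leqslant b_c\leqslant1$, and $b_c$ has dyadic rank at most $R$;
\item $b_c$ commutes with all $Q_{c',k}$ for $c'\geqslant c$;
\item $Z_c:=\tr\big(b_cQ^{(c)}\cdots Q^{(n)}\big)\geqslant\gamma^{n(c-1)}$, where the trace is over the lines $c,\dots,n+1$.
\end{enumerate}
These hold for $b_1=1$, because $P$ is a non-zero projection.

Suppose that $b_c$ is given and $c\leqslant n$. By (a) and (b), the operator $b_cQ^{(c)}\cdots Q^{(n)}$ is a product of commuting positive operators. So
\[
\rho(x)=\tr\big(x\,b_cQ^{(c)}\cdots Q^{(n)}\big)
\]
is a positive functional on the operators of line $c$, with $\rho(1)=Z_c>0$. Apply Proposition~\ref{prop:step} to $b_c$, the strip $(Q_{c,k})_k$ and $\rho$, and put $b_{c+1}=b^+$.

Property (a) for $b_{c+1}$ is part (ii) of that proposition. A term $Q_{c',k}$ with $c'>c$ commutes with $b_cQ^{(c)}$ and acts trivially on line $c$. It therefore commutes with the partial expectation $b_{c+1}=\langle\xi|b_cQ^{(c)}|\xi\rangle$, which proves (b). Finally,
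\[
Z_{c+1}=\rho(|\xi\rangle\langle\xi|)\geqslant\gamma^nZ_c ,
\]
which proves (c). In particular $b_{c+1}\neq0$, so part (iii) of the proposition provides $W_c$ with $\Phi_c(W_c,b_c)=b_{c+1}$. At the end we have $\tr b_{n+1}=Z_{n+1}\geqslant\delta$.

By Proposition~\ref{prop:step} and Lemma~\ref{lem:networks}\,(i), all $W_c$ and $b_c$ have networks of width at most $R^2$ with entries of modulus at most $d^n$. Keep $b_1=1$, and round the entries of the other networks to $2^{-s}\Z[i]$. The result is a certificate, and each operator has moved by at most $2nB2^{-s}$.

By \eqref{eq:Phi}, the rounded operators satisfy
\[
\|\Phi_c(W_c,b_c)-b_{c+1}\|_2\leqslant(2\Gamma+1)\,2nB2^{-s}\leqslant\varepsilon/2 .
\]
With \eqref{eq:approx} this shows that test (ii) succeeds. The trace of $b_{n+1}$ has moved by at most $2n\Gamma2^{-s}\leqslant\delta/2$, so test (iii) succeeds too.
\end{proof}

A certificate has $O(n^2R^6)$ entries of $O(s)$ bits each, and Lemma~\ref{lem:networks}\,(ii) bounds the time needed for the tests. Together with Lemmas~\ref{lem:sound} and~\ref{lem:complete}, this proves the main result.

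\begin{theorem}\label{thm:main}
Let $(Q_{c,k})$ be commuting plaquette projections on an $n\times n$ lattice of $d$-dimensional sites. Their product is non-zero if and only if the verifier of Construction~\ref{con:verifier} accepts some certificate. Certificates have $n^{O(\log d)}$ bits, and the verifier runs in time polynomial in $n^{\log d}$ and the input length, uniformly in $d$. In particular, $\CLH(d)\in\NP$ for every $d$.
\end{theorem}

\begin{remark}
We have not tried to optimise the exponent. As in \cite{Sch,IJ}, the certificate proves that a ground state exists without giving a circuit that prepares it. The skeleta and the algebras $N(J)$ appear only in the existence proof. This matters because $N(J)$ does not depend continuously on $b$, whereas every quantity computed by the verifier does.
\end{remark}

\appendix

\section{Proof of Theorem \ref{thm:few}}\label{app:few}

Fix an admissible skeleton of $(0,n]$ and a dyadic interval $\sigma=(u,u']$ with $|\sigma|=2^l$. We say that a cell $J$ \textsl{crosses} $\sigma$ if
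\[
J\cap\sigma\neq\varnothing,\qquad J\not\subset\sigma,\qquad\sigma\not\subset J^\circ .
\]

\begin{lemma}\label{lem:cross}
At most $34$ cells cross $\sigma$.
\end{lemma}

\begin{proof}
A crossing cell has $u$ or $u'$ inside it. By the reflection symmetry of all definitions, it suffices to show that at most $17$ crossing cells have $u'$ inside.

The cells with $u'$ inside form a chain of successive children. Each of them meets $\sigma$ without being contained in it, and the condition $\sigma\not\subset J^\circ$ passes from a cell to its children. So the crossing cells among them form a sequence $J_1,\dots,J_q$ in which $J_{i+1}$ is a child of $J_i$. We may assume $q\geqslant2$.

Write $J_1^\circ=(a,a']$ and $J_2=(x,y]$. The cut $u'$ is inside $J_2$, and hence inside $J_1^\circ$. As $J_1^\circ$ does not contain $\sigma$, we have $a>u$. The cell $J_2$ is a piece of a Whitney partition of an interval whose left cut is at least $a$. So \eqref{eq:size} and $x<u'$ give
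\[
|J_2|\leqslant16(x-a+1)\leqslant16\cdot2^l .
\]

Let $h_i$ be the number of cuts of height at least $l$ inside $J_i$. Then $h_2\leqslant16$. Also $h_q\geqslant1$, since $u'$ is such a cut. For $2\leqslant i<q$ the cut $u'$ is inside $J_i^\circ$, so the pivot of $J_i^\circ$ has height at least $l$. This pivot is inside $J_i$ but not inside any child of $J_i$. Hence $h_{i+1}<h_i$, and it follows that $q\leqslant17$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:few}]
Call $(0,n]$ and the non-empty interiors of cells \textsl{frames}, so that each family partitions one frame. Let $M\in\mathcal M_\sigma$. If $M$ has a parent, then by maximality the parent is not contained in $\sigma$. So either $M$ is a child of a crossing cell, or the frame of its family contains $\sigma$.

The frames containing $\sigma$ are nested. If such a frame is not the smallest one, then a member of its family contains $\sigma$ in its interior, and no member of that family can lie in $\sigma$. So only one family is of the second kind. By Lemma~\ref{lem:cross}, at most $34+1$ families meet $\mathcal M_\sigma$.

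Now let $k\in\sigma$ be a site not covered by $\mathcal M_\sigma$, and let $J$ be the cell with end site $k$. Then $J\not\subset\sigma$. Also $\sigma\not\subset J^\circ$, because $k\notin J^\circ$. So $k$ is an end site of a crossing cell, and there are at most $68$ such sites.
\end{proof}

\section{Hamiltonians of finite range}\label{app:range}

Fix $d$ and $r\geqslant1$. An instance of the \textsl{commuting ground state energy problem} consists of
\begin{itemize}
\item a rectangular lattice of $d$-dimensional sites, with side lengths given in unary and with open or periodic boundary conditions in each direction,
\item commuting self-adjoint terms $h_j$ with Gaussian rational entries, each acting on a set of diameter at most $r$,
\item rational numbers $\alpha<\beta$.
\end{itemize}
The task is to distinguish $E_0\leqslant\alpha$ from $E_0\geqslant\beta$, where $E_0$ is the least eigenvalue of $\sum_jh_j$. The gap $\beta-\alpha$ may be exponentially small.

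\begin{theorem}\label{thm:range}
In two dimensions, the commuting ground state energy problem is in $\NP$ for all $d$ and $r$. In any fixed dimension $D\geqslant3$, for side lengths at most $n$, it has certificates that can be verified in time $2^{O(n^{D-2}\log n)}$ times a polynomial in the input length.
\end{theorem}

\begin{proof}
The first part of the certificate selects an eigenvalue $\lambda_j$ of each $h_j$, by its position in the ordered list of distinct eigenvalues. Let $\Pi_j$ be the corresponding spectral projection. The $h_j$ have bounded size, and their distinct eigenvalues are separated by $2^{-\mathrm{poly}}$ in the input length. Hence $\lambda_j$, and by Lagrange interpolation also $\Pi_j$, can be approximated to any polynomial number of bits in polynomial time.

The verifier computes $\sum_j\lambda_j$ to within $(\beta-\alpha)/4$ and checks that the result is below $(\alpha+\beta)/2$. Since the terms commute, the eigenvalues of $\sum_jh_j$ are exactly the sums $\sum_j\lambda_j$ for which $\prod_jΠ_j\neq0$. It remains to certify this last condition.

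Let $D=2$. Fold each periodic direction of length $a$ by the map $x\mapsto\min(x,a-x)$ on $\{0,\dots,a-1\}$. This map is at most two-to-one and does not increase distances. Then merge $r\times r$ blocks into single sites, and add idle qudits so that all new sites have dimension $d'=d^{4r^2}$. Each $\Pi_j$ now acts within one plaquette. Assign it to such a plaquette, and multiply the projections assigned to the same plaquette. After padding to a square, this is an instance of $\CLH(d')$ with an encoding as in Section~\ref{sec:verifier}, so Theorem~\ref{thm:main} applies.

For $D\geqslant3$ we also merge all sites that agree in their first two coordinates. Then $\log d'=O(n^{D-2})$, and the claim follows from the uniformity in the local dimension in Theorem~\ref{thm:main}.
\end{proof}

For large enough $d$, diagonal terms already encode bounded tiling problems, so the two-dimensional problem is $\NP$-complete. Our argument does not give membership in $\NP$ for $D\geqslant3$, or for general interaction graphs.

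\end{document}
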